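# Finite-dimensional simple modules and primitive ideals of quasi-split ıquantum groups of equal rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every complex simple Lie algebra has exactly one quasi-split symmetric pair of equal rank. For the corresponding ıquantum group at generic $q$, we classify all finite-dimensional simple modules and all primitive ideals, up to rescaling automorphisms. The answer is uniform in the Cartan type and is governed by spherical conjugacy classes. The proof applies the iHopf construction of Chen, Lu, Pan, Ruan and Wang to the quantum coordinate ring.

## 1. Introduction

### 1.1. The problem and previous results

An ıquantum group is a coideal subalgebra of $U_q(\mathfrak g)$ that quantizes the fixed subalgebra of an involution of $\mathfrak g$. Classifying its finite-dimensional simple modules is a basic open problem; see [W2] and [SW]. The best previous results known to me are the following.

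- Classifications exist in type AI (Iorgov–Klimyk [IK]), type AII (Molev [Mo]) and type DII (Kolb–Stephens [KS]). Already in type AI there are "nonclassical" modules, which have no limit at $q=1$.
- In quasi-split type AIII, Watanabe [W1] classified the simple modules of classical weight. Aldenhoven–Koelink–Román [AKR] treated $\mathfrak{sl}_3$. For $\mathfrak{gl}_4$, Stroppel–Wang [SW] classified the finite-dimensional simple quotients of "good" Verma modules. In every rank, L. Wang [Wa] showed that finite-dimensional simple weight modules are quotients of Verma modules.
- In arbitrary type, Schlösser [Sc] classified the one-dimensional modules, and Watanabe [W2] developed a theory of integrable modules.

We solve the problem, with no restriction on the modules, for the Satake diagrams without black nodes whose involution is $\tau=-w_0$. These are quasi-split AIII, EII, the quasi-split nonsplit form of $D_{2m+1}$, and the split forms of $B_n,C_n,D_{2m},E_7,E_8,F_4,G_2$. Other Satake diagrams are not treated.

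### 1.2. The result

The ground field is $\mathbb C$, and $q$ is a positive transcendental real number. This also covers the ground field $\overline{\mathbb C(q)}$ with $q$ an indeterminate, since that field is isomorphic to $\mathbb C$.

Let $G$ be a simply connected simple group with Lie algebra $\mathfrak g$, Borel subgroup $B=TN$ and Weyl group $W$. Let $P\supset Q$ be the weight and root lattices, and put $\tau=-w_0$. Write $P^\tau,Q^\tau$ for the $\tau$-fixed sublattices.

Let $\mathbf f=\bigoplus_\beta\mathbf f_\beta$ be the algebra with generators $\vartheta_i$ and the quantum Serre relations. The quantum Borel algebra is $\mathbf B=\bigoplus_{\mu\in P}h_\mu\mathbf f$. Here the $h_\mu$ are grouplike, $h_\mu\vartheta_i=q^{(\mu,\alpha_i)}\vartheta_ih_\mu$, and $\Delta\vartheta_i=\vartheta_i\otimes1+h_{\alpha_i}\otimes\vartheta_i$. It has a symmetric Hopf pairing given by
$$\psi(h_\mu,h_\nu)=q^{(\tau\mu,\nu)},\qquad \psi(h_\mu,\vartheta_i)=0,\qquad \psi(\vartheta_i,\vartheta_j)=\delta_{\tau i,j}(q_i-q_i^{-1}).$$
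The *iHopf algebra* of a Hopf algebra with a Hopf pairing $\psi$ is the same vector space with the product
$$a*b=\sum\psi(b_{(2)},a_{(1)})\,a_{(2)}b_{(1)}.$$

Let $A=(\mathbf B,*)$. By [CLPRW, Theorem B], its subalgebra $\bigoplus_{\mu\in Q}h_\mu\mathbf f$ is the universal ıquantum group $\widetilde{\mathbf U}^\imath$. So $A$ is the simply connected form of $\widetilde{\mathbf U}^\imath$. For $y\in h_\nu\mathbf f_\beta$, the definition gives
$$h_\mu*y=q^{(\tau\mu,\nu)}h_\mu y=q^{(\mu-\tau\mu,\beta)}\,y*h_\mu. \tag{1.1}$$
The algebra $A$ is $Q$-graded by $\deg\vartheta_i=-\alpha_{\tau i}$ and $\deg h_\mu=-\mu-\tau\mu$. Hence $T$ acts on $A$ by rescaling the generators.

A *parameter* is a pair $(s,J)$, taken up to $W$-conjugacy, such that:

- $s$ lies in the maximal compact subgroup $T_c$ of $T$. We put $H=Z_G(s)$, a connected reductive group, and $\mathfrak h=\operatorname{Lie}H$.
- $J$ is a primitive ideal of the ordinary enveloping algebra $\mathcal U(\mathfrak h)$ whose infinitesimal character is real, that is, represented in $P_{\mathbb R}=P\otimes\mathbb R$.

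By the theorem of Borho–Brylinski and Joseph, the associated variety of $J$ is the closure of one nilpotent orbit $He$. Let $m(J)$ be the multiplicity of $\operatorname{gr}(\mathcal U(\mathfrak h)/J)$ along this orbit. Let $C(s,J)$ be the conjugacy class of $s\exp(e)$ in $G$.

A class $C$ is *spherical* if it has a dense $B$-orbit. We write $\mathfrak X(C)$ for the group of weights of $B$-eigenfunctions in $\mathbb C(C)$.

**Theorem 1.**

(a) The $T$-orbits of primitive ideals of $A$ are in bijection with the parameters $(s,J)$ such that $C=C(s,J)$ meets $Bw_0B$.

(b) The ideals in such an orbit have finite codimension if and only if $C$ is spherical. Thus the $T$-orbits of finite-dimensional simple $A$-modules are in bijection with the parameters for which $C$ is spherical and meets $Bw_0B$.

(c) Let $\Sigma$ be such a module. Let $n(\Sigma)$ be the number of modules in its orbit on which the central elements $h_\mu$, $\mu\in P^\tau$, act as they do on $\Sigma$. Then $n(\Sigma)$ is a power of $2$, and
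$$n(\Sigma)\,(\dim\Sigma)^2=m(J)\,[\mathfrak X(C):2P^\tau].$$

Spherical classes are classified in [CCC] and [Ca]. Those meeting $Bw_0B$ are listed below, where $1^*$ pads a partition with ones. The proof of Theorem 1 does not use the table.

| $\mathfrak g$ | $\mathfrak h$, with $e=0$ | $e$, with $\mathfrak h=\mathfrak g$ | other $\mathfrak h$; $e$ |
|---|---|---|---|
| $\mathfrak{sl}_n$ | $\mathfrak s(\mathfrak{gl}_{\lceil n/2\rceil}\oplus\mathfrak{gl}_{\lfloor n/2\rfloor})$ | $(2^{\lfloor n/2\rfloor},1^*)$ | |
| $\mathfrak{so}_{2n+1}$, $n\ge2$ | $\mathfrak{so}_n\oplus\mathfrak{so}_{n+1}$ or $\mathfrak{gl}_n$ | $(3,2^{2\lfloor(n-1)/2\rfloor},1^*)$ | $\mathfrak{so}_{2n}$; $(2^{2\lfloor n/2\rfloor},1^*)$ |
| $\mathfrak{sp}_{2n}$, $n\ge3$ | $\mathfrak{gl}_n$ | $(2^n)$ | $\mathfrak{sp}_{2\lceil n/2\rceil}\oplus\mathfrak{sp}_{2\lfloor n/2\rfloor}$; minimal in a largest factor |
| $\mathfrak{so}_{2n}$, $n\ge4$ | $\mathfrak{so}_{2\lceil n/2\rceil}\oplus\mathfrak{so}_{2\lfloor n/2\rfloor}$ | $(3,2^{2\lfloor n/2\rfloor-2},1^*)$ | |
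| $E_6$ | $A_5A_1$ | $3A_1$ | |
| $E_7$ | $A_7$ | $4A_1$ | |
| $E_8$ | $D_8$ | $4A_1$ | |
| $F_4$ | $C_3A_1$ | $A_1+\tilde A_1$ | $B_4$; minimal |
| $G_2$ | $A_1\tilde A_1$ | $\tilde A_1$ | |

When $e=0$, the ideal $J$ annihilates a finite-dimensional simple $\mathfrak h$-module, and $m(J)$ is the square of its dimension. In general, the ideals $J$ with a given associated variety are known from the work of Joseph and Barbasch–Vogan; see [Ja] for background.

**Corollary 2.** Let $\mathbf U^\imath_\varsigma$ be Letzter's coideal subalgebra for this Satake diagram. Its finite-dimensional simple modules, modulo the finite group $\operatorname{Hom}(Q^\tau,\pm1)$ of sign twists, are in bijection with the parameters in Theorem 1(b), modulo $(s,J)\sim(zs,J)$ for $z\in Z(G)$.

**Corollary 3 (type AIII).** Let $\mathfrak g=\mathfrak{sl}_n$. Order each coset of $q^{2\mathbb Z}$ in $\mathbb C^\times$ by exponents. Consider families of possibly empty semistandard tableaux, one with entries in each coset. The $T$-orbits of finite-dimensional simple $A$-modules correspond to the families whose entries have product $1$ and which have exactly two columns altogether, of lengths $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$. Moreover, $\dim\Sigma=\sqrt{m(J)}$.

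### 1.3. Method and credit

Section 2 shows that the locally finite part $\mathcal F$ of $U_q(\mathfrak g)$ is itself an iHopf algebra. Functoriality of the iHopf construction then identifies $A$ with a central localization of the centralizer of $U_q(\mathfrak n)$ in $\mathcal F$. Section 3 uses this to match the ideals of $A$ and $\mathcal F$. Section 4 compares $\mathcal F$ with the algebras $\mathcal U(\mathfrak h)$. Section 5 translates the resulting conditions into geometry.

Maps from reflection equation algebras such as $\mathcal F$ to coideal subalgebras go back to Noumi; see [KSt] and [DM]. A different deformed product realizing ıquantum groups is due to Kolb–Yakimov [KY]. Section 3 is modelled on Losev's treatment of finite $W$-algebras [Los]. Section 4 adapts methods of Bernstein–Gelfand [BG], Vogan, Soergel and Fiebig [Fi]. Related comparisons of quantum and classical highest weight modules appear in [JL2] and [FL]; we prove the form we need. At roots of unity, Song–Zhang [SZ] relate ıquantum groups to twisted conjugacy classes.

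## 2. The locally finite part as an iHopf algebra

### 2.1. Conventions and quoted results

Let $U=U_q(\mathfrak g)$ have generators $E_i,F_i,K_\mu$ ($\mu\in P$). Put $K_i=K_{\alpha_i}$ and
$$\Delta E_i=E_i\otimes K_i+1\otimes E_i,\qquad \Delta F_i=F_i\otimes1+K_i^{-1}\otimes F_i.$$
Write $U^{\ge}=U^0U^+$. Let $U^{\rm ev}$ be the subalgebra generated by the $E_iK_i^{-1}$, $F_i$ and $K_{2\mu}$. Finite-dimensional $U$-modules are always of type 1. The simple one $V_\lambda$ has highest weight vector $v_\lambda$, with dual functional $\xi_\lambda$.

Put $\operatorname{ad}(u)x=\sum u_{(1)}xS(u_{(2)})$. Then
$$yx=\sum\operatorname{ad}(y_{(1)})(x)\,y_{(2)}. \tag{2.1}$$
Let $\mathcal F\subset U$ be the ad-locally finite subalgebra, graded by ad-weights. Let $\mathcal F^+$ be the span of its highest weight vectors. Since $\operatorname{ad}(E_i)x=[E_i,x]K_i^{-1}$, this is the centralizer of $U^+$ in $\mathcal F$. It contains the centre $Z$ of $U$.

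Let $\mathcal G$ be the Hopf algebra spanned by the matrix coefficients $c_{\xi,v}$ of the $V_\lambda$. We use the following published results.

**(Q1)** The universal $R$-matrix is $R=q^\Omega\sum_{\beta\ge0}\Theta_\beta$. Here $q^\Omega$ acts by $q^{(\mu,\nu)}$ in weight $(\mu,\nu)$, each $\Theta_\beta\in U^+_\beta\otimes U^-_{-\beta}$ is a nondegenerate tensor, and $\Theta_0=1$. There is an invertible $\mathsf X\in\prod_\lambda\operatorname{End}V_\lambda$ with $\Delta\mathsf X=(\mathsf X\otimes\mathsf X)R$. Conjugation by $\mathsf X$ is the involution
$$\omega:\ E_i\mapsto-F_{\tau i},\quad F_i\mapsto-E_{\tau i},\quad K_\mu\mapsto K_{-\tau\mu}.$$
It reverses the coproduct, and $(\omega\otimes\omega)R=R_{21}$. This is due to Kirillov–Reshetikhin and Levendorskii–Soibelman; see [ST].

**(Q2)** The map $a\mapsto(a\otimes1)(R_{21}R)$ is a linear bijection $\mathcal G\to\mathcal F$. It sends the coefficients of $V_\lambda$ onto $\operatorname{ad}(U)K_{2\lambda}\subset U^{\rm ev}$. The algebra $\mathcal F$ is noetherian. See [JL1], [Jo, Chapter 7] and [VY].

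**(Q3)** Let $M_\Lambda$ be the Verma module of highest weight $\Lambda\in\operatorname{Hom}(P,\mathbb C^\times)=T$, and put $t=(\Lambda q^\rho)^2$. Characters of $Z$ correspond bijectively to $T/W$, and the central character $\chi$ of $M_\Lambda$ corresponds to $Wt$. One has $\operatorname{Ann}_{\mathcal F}M_\Lambda=\mathcal F\ker\chi$. The multiplicity of $V_\mu$ in $\mathcal F/\mathcal F\ker\chi$ is the dimension of the zero weight space $V_\mu[0]$. See [JL1] and [JL2].

**(Q4)** Up to a unit, the Shapovalov determinant of $M_\Lambda$ in depth $\beta$ is
$$\prod_{\alpha>0,\ m\ge1}\big(\alpha(t)-q^{m(\alpha,\alpha)}\big)^{\mathcal P(\beta-m\alpha)},$$
where $\mathcal P$ is Kostant's partition function. This is due to De Concini–Kac; see [Jo].

We also use the classical versions of (Q3) and (Q4) for $\mathcal U(\mathfrak h)$.

### 2.2. The homomorphism to $A$

Put
$$\Phi=(1\otimes\omega)R,\qquad \mathsf K=(\mathsf X\otimes1)R_{21}R.$$
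For $a,b\in\mathcal G$ define
$$\varphi(a,b)=(a\otimes b)\Phi,\qquad p(a)=(a\otimes1)\Phi,\qquad \iota(a)=(a\otimes1)\mathsf K.$$
By (Q2), $\iota:\mathcal G\to\mathcal F$ is bijective. If $\xi\in V_\lambda[\lambda-\beta]^*$ and $v\in V_\lambda[\lambda-\gamma]$, then (Q1) gives
$$p(c_{\xi,v})\in K_{-\tau(\lambda-\beta)}\,U^+_{\tau(\gamma-\beta)}. \tag{2.2}$$
Since $\Theta_\gamma$ is nondegenerate, $v\mapsto p(c_{\xi_\lambda,v})$ injects $V_\lambda[\lambda-\gamma]$ into $K_{-\tau\lambda}U^+_{\tau\gamma}$. For $\lambda$ sufficiently dominant it is bijective, by comparison of dimensions.

**Proposition 2.1.** Identify $\mathbf B$ with $(U^{\ge})^{\rm cop}$ by $h_\mu=K_\mu$ and $\vartheta_i=c_iE_i$, for suitable $c_i\ne0$. Then $\pi=p\circ\iota^{-1}:\mathcal F\to A$ is a surjective homomorphism of graded algebras.

*Proof.* By (Q1) and the hexagon identities,
$$\Phi_{21}=\Phi,\qquad(\Delta\otimes1)\Phi=\Phi_{13}\Phi_{23},\qquad(1\otimes\Delta)\Phi=\Phi_{12}\Phi_{13}.$$
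So $\varphi$ is a symmetric Hopf pairing, and $p:\mathcal G\to U^\ge$ is a Hopf map. Its image contains all $K_\mu$ and $E_i$, so it is onto.

Since $\varphi(a,b)=b(p(a))$, the pairing descends to $U^\ge$. There $\varphi(K_\mu,K_\nu)=q^{-(\tau\mu,\nu)}$ and $\varphi(K_\mu,E_i)=0$, while $\varphi(E_i,E_j)\ne0$ exactly when $j=\tau i$. The form $\psi(a,b)=\varphi(a,S^{-1}b)$ is a symmetric Hopf pairing on $\mathcal G^{\rm cop}$. For suitable $c_i$, it descends to the pairing $\psi$ of §1.2.

The Yang–Baxter equation gives
$$R_{12}\,(\Delta\otimes1)(R_{21}R)=R_{12}R_{32}R_{31}R_{13}R_{23}=R_{31}R_{13}\,R_{12}\,R_{32}R_{23}.$$
Multiplying on the left by $\mathsf X_1\mathsf X_2$ yields $(\Delta\otimes1)\mathsf K=\mathsf K_{13}\Phi_{12}\mathsf K_{23}$. This says that
$$\iota(ab)=\sum\iota(a_{(1)})\,\varphi(a_{(2)},b_{(1)})\,\iota(b_{(2)}).$$
Using $\sum b_{(2)}S^{-1}(b_{(1)})=\varepsilon(b)$, we invert it to obtain
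$$\iota(a)\iota(b)=\sum\psi(b_{(1)},a_{(2)})\,\iota(a_{(1)}b_{(2)}).$$
Thus $\iota$ identifies $\mathcal F$ with the iHopf algebra of $(\mathcal G^{\rm cop},\psi)$. A Hopf map preserving the pairings preserves the iHopf products, so $\pi$ is a surjective algebra homomorphism.

Since $R_{21}R$ commutes with $\Delta(U)$, we have
$$\operatorname{ad}(u)\,\iota(c_{\xi,v})=\sum\iota(c_{u_{(1)}\xi,\,u_{(2)}v}),\qquad\text{where }(u\xi)(x)=\xi(\omega S(u)x).$$
Under this action $V_\lambda^*\cong V_{\tau\lambda}$, with highest weight vector $\xi_\lambda$. Hence
$$\mathcal F\cong\bigoplus_\lambda V_{\tau\lambda}\otimes V_\lambda. \tag{2.3}$$
In the situation of (2.2), the weight of $\iota(c_{\xi,v})$ is $\tau(\lambda-\beta)+\lambda-\gamma$. This equals the degree of $p(c_{\xi,v})$. ∎

The hexagon identities also give
$$(1\otimes\Delta)\mathsf K=\Phi_{12}\,\mathsf K_{13}\,R_{12}. \tag{2.4}$$
In particular $\Delta\mathcal F\subset U\otimes\mathcal F$.

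Put $d=\iota(c_{\xi_\rho,v_\rho})\in\mathcal F^+_{2\rho}$. Then $\pi(d)=h_{-\rho}$, which is a central unit of $A$ by (1.1). The functional $\xi_\rho\circ\mathsf X$ is supported on the lowest weight space. Therefore
$$0\ne d\in K_{-\rho}U^+_{2\rho}K_\rho=U^+_{2\rho}. \tag{2.5}$$

**Proposition 2.2.** The map $\pi$ is injective on $\mathcal F^+$ and induces an isomorphism $\mathcal F^+[d^{-1}]\cong A$.

*Proof.* We use two standard facts about tensor products. A highest weight vector of $V_{\tau\lambda}\otimes V_\lambda$ is determined by its component $\xi_\lambda\otimes v$. Every $v\in V_\lambda[\lambda-\gamma]$ occurs as such a component when $\lambda$ is sufficiently dominant relative to $\gamma$.

Let $0\ne x=\sum x_\lambda\in\mathcal F^+$, decomposed as in (2.3). Choose $\lambda$ maximal with $x_\lambda\ne0$. By (2.2), the component of $\pi(x)$ in $h_{-\tau\lambda}\mathbf f$ is $p(c_{\xi_\lambda,v})\neq0$. This proves injectivity.

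Now let $y\in\mathbf f_{\tau\gamma}$. For sufficiently dominant $\lambda$, there is $x\in\mathcal F^+$ such that $\pi(x)$ equals $h_{-\tau\lambda}y$ plus terms of smaller height in $\mathbf f$. Induction on height, together with (1.1), gives $A=\sum_\mu h_\mu*\pi(\mathcal F^+)$.

Finally, $\pi(\mathcal F^+)$ contains $h_{-\lambda}$ for all dominant $\lambda$. So every $h_\mu$ lies in $\pi(\mathcal F^+)[\pi(d)^{-1}]$. ∎

From now on we regard $\mathcal F^+$ also as a subalgebra of $A$.

## 3. The correspondence of ideals

Call an ideal of $\mathcal F$ *stable* if it is $\operatorname{ad}(U)$-stable. A *stable prime* is a proper stable ideal that is prime with respect to products of stable ideals. *Graded primes* of $A$ are defined likewise.

For a stable ideal $I$ put $I^+=I\cap\mathcal F^+$. Then $I=\operatorname{ad}(U)I^+$, and $\dim(\mathcal F^+/I^+)_\mu$ is the multiplicity of $V_\mu$ in $\mathcal F/I$.

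For a graded ideal $\mathfrak a\subset A$ put
$$\mathfrak a^\dagger=\{x\in\mathcal F:\ \pi(\operatorname{ad}(U^\ge)x)\subset\mathfrak a\}.$$

**Lemma 3.1.** The space $\mathfrak a^\dagger$ is a stable ideal, $(\mathfrak a^\dagger)^+=\mathfrak a\cap\mathcal F^+$, and $\pi(\mathfrak a^\dagger)=\mathfrak a$. Every stable ideal $I$ satisfies $\pi(I)=I^+[d^{-1}]$.

*Proof.* Since $U^\ge$ is a Hopf subalgebra, $\mathfrak a^\dagger$ is an $\operatorname{ad}(U^\ge)$-stable ideal.

Let $a=c_{\xi_\rho,F_iv_\rho}$ and $y=\iota(a)$. By (2.4),
$$(1\otimes\pi)\Delta y=(a\otimes1\otimes1)(\Phi_{12}\Phi_{13}R_{12}).$$
Each of the three factors weakly raises weights in the first leg, and $a$ extracts total weight $\alpha_i$. So this element has the form
$$b_1\,K_\bullet E_{\tau i}\otimes h_\bullet+b_2\,K_\bullet\otimes h_\bullet\vartheta_{\tau i}+b_3\,K_\bullet F_i\otimes h_\bullet,\qquad b_3\neq0,$$
where the bullets stand for various weights.

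Apply $\pi$ to (2.1), with this $y$ and a homogeneous $x\in\mathfrak a^\dagger$. The left side and the first two terms on the right lie in $\mathfrak a$. Since $h_\bullet$ is a unit, $\pi(\operatorname{ad}(F_i)x)\in\mathfrak a$. As $U^\ge F_i\subset F_iU^\ge+U^\ge$, it follows that $\operatorname{ad}(F_i)x\in\mathfrak a^\dagger$. So $\mathfrak a^\dagger$ is stable.

The formula for $(\mathfrak a^\dagger)^+$ is immediate from the definition. With Proposition 2.2 it gives $\pi(\mathfrak a^\dagger)=\mathfrak a$.

Given $I$, take $\mathfrak a=I^+[d^{-1}]$. Then $I=\operatorname{ad}(U)I^+\subset\mathfrak a^\dagger$, so $\pi(I)\subset\mathfrak a\subset\pi(I)$. ∎

**Proposition 3.2.** The maps $I\mapsto\pi(I)$ and $\mathfrak a\mapsto\mathfrak a^\dagger$ are inverse bijections between the stable primes containing no power of $d$ and the graded primes of $A$. For corresponding ideals, $d$ is a non-zero-divisor in $\mathcal F^+/I^+$, and
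$$A/\mathfrak a=(\mathcal F^+/I^+)[d^{-1}].$$

*Proof.* By (2.5), $\Delta d=1\otimes d+\sum u_j\otimes z_j$ with $u_j\in U^+_{\beta_j}$, $\beta_j>0$ and $z_j\in\mathcal F\cap K_{\beta_j}U^+$. Since $d$ centralizes $U^+$, it commutes with each $z_j$ up to a power of $q$.

Given $x\in\mathcal F$, choose $k$ such that $\operatorname{ad}(U^+_\beta)x=0$ whenever $\beta$ has height greater than $k$. Then (2.1) gives
$$d^nx\in\mathcal Fd^{\,n-k}\qquad(n\ge k). \tag{3.1}$$

Let $I$ be a stable prime containing no power of $d$. Put
$$I'=\{x\in\mathcal F: d^nx\in I\text{ for some }n\}.$$
By (3.1), this is a two-sided ideal. It is clearly $\operatorname{ad}(U^\ge)$-stable. It is also $\operatorname{ad}(F_i)$-stable, because
$$\operatorname{ad}(F_i)(d^nx)=\operatorname{ad}(F_i)(d^n)\,x+q^{-2n(\rho,\alpha_i)}d^n\operatorname{ad}(F_i)x.$$
Since $\mathcal F$ is noetherian, $d^mI'\subset I$ for some $m$. So the stable ideal $\{y:yI'\subset I\}$ is not contained in $I$, and primeness gives $I'=I$. Thus $d$ is a non-zero-divisor modulo $I^+$. By Lemma 3.1, $\pi(I)^\dagger$ and $I$ have the same highest weight vectors, so they are equal.

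If graded ideals satisfy $\mathfrak a_1\mathfrak a_2\subset\pi(I)$, then $\mathfrak a_1^\dagger\mathfrak a_2^\dagger\subset\pi(I)^\dagger=I$. Hence $\pi(I)$ is a graded prime.

Conversely, let $\mathfrak a$ be a graded prime, and let stable ideals satisfy $I_1I_2\subset\mathfrak a^\dagger$. Then $\pi(I_j)\subset\mathfrak a$ for some $j$, so $I_j\subset\mathfrak a^\dagger$. No power of $d$ lies in $\mathfrak a^\dagger$, because $\pi(d)$ is a unit. ∎

We next detect the condition on $d$ from multiplicities alone. Call a sum of finite-dimensional simple modules *deep* if for every $c$ it contains some $V_\mu$ with $\mu\in c\rho+P^+$. Call it *bounded* if its multiplicities are bounded. Let
$$\mathcal N=\bigoplus_{\mu\in\rho+P^+}\mathcal F^+_\mu,$$
which is an ideal of $\mathcal F^+$.

**Lemma 3.3.** For every $k$ there is $c$ such that $\mathcal F^+_\mu\subset\mathcal N^k$ for all $\mu\in c\rho+P^+$.

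*Proof.* It suffices to show that $\mathcal N$ is finitely generated as a left ideal. Indeed, if its generators $n_j$ have weights $\nu_j$, then $\mathcal F^+_\mu=\sum_j\mathcal F^+_{\mu-\nu_j}n_j$ for regular $\mu$, and we iterate.

Let $\mathcal C=\bigoplus_\mu V_\mu$ with the Cartan product. Let $\mathcal E=\mathcal F\otimes\mathcal C$ be the braided tensor product of $U$-module algebras. Writing $R=\sum R'\otimes R''$, its cross relation is
$$cy=\sum(R''\cdot y)(R'\cdot c)\qquad(c\in\mathcal C,\ y\in\mathcal F).$$
The same relation holds up to a nonzero scalar for $c\in V_\mu$ and $y\in V_\nu$ in $\mathcal C$, since $V_{\mu+\nu}$ occurs once in $V_\mu\otimes V_\nu$.

List weight bases of the fundamental modules as $c_1,\dots,c_r$, in order of decreasing height. They generate $\mathcal E$ over $\mathcal F$. Give them degree $1$, and give $\mathcal F$ degree $0$. The relations show that $c_l$ is normal modulo the ideal $(c_1,\dots,c_{l-1})$. The quotient by all the $c_l$ is the noetherian ring $\mathcal F$.

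An $\mathbb N$-graded ring is noetherian if its quotient by a homogeneous normal element of positive degree is noetherian ([ATV, Lemma 8.2]; the proof does not use connectedness). So $\mathcal E$ is noetherian. Its ring of invariants $\mathcal E^U$ is a direct summand as an $\mathcal E^U$-bimodule, so it is noetherian too.

Taking the coefficient of the lowest weight vector identifies $(\mathcal F\otimes V_\mu)^U$ with $\mathcal F^+_{\tau\mu}$. Since $R'$ weakly raises weights, this identification preserves products of homogeneous elements up to powers of $q$. Hence graded left ideals of $\mathcal F^+$ are finitely generated. ∎

**Proposition 3.4.** Let $L$ be a $U$-module and $I=\operatorname{Ann}_{\mathcal F}L$. Then $I$ contains no power of $d$ if and only if $\mathcal F/I$ is deep.

*Proof.* If $I$ contains no power of $d$, then every $V_{2n\rho}$ occurs in $\mathcal F/I$.

Conversely, suppose $d^n\in I$. Put
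$$\mathfrak z=\{z\in U^+:\ \mathcal N^kzL=0\text{ for some }k\}.$$
It contains the nonzero element $d^n$. For $z\in U^+_\beta$ write
$$\Delta z=1\otimes z+\sum_iE_i\otimes K_i\partial_i(z)+\cdots,$$
where the omitted terms have height at least $2$ in the first leg. If $z\ne0$ and $\beta\ne0$, then some $\partial_i(z)$ is nonzero [Lu, 1.2.15].

Let $v\in\mathcal F^+_\mu$ with $\mu$ regular, and put $x=\operatorname{ad}(F_i)v$. Then $\operatorname{ad}(E_j)x=\delta_{ij}bv$, where $b=[\langle\mu,\alpha_i^\vee\rangle]_{q_i}\ne0$. By (2.1),
$$zx-xz=b\,vK_i\partial_i(z).$$
Suppose $\mathcal N^kzL=0$. Multiply this identity by $\mathcal N^k$ on both sides. Since $U^+$ commutes with $\mathcal N$, both terms on the left kill $L$. Since $K_i$ is invertible and normalizes $\mathcal N$, letting $v$ vary gives $\mathcal N^{2k+1}\partial_i(z)L=0$.

So the homogeneous elements of $\mathfrak z$ are closed under all $\partial_i$. Hence $1\in\mathfrak z$, which means $\mathcal N^k\subset I$ for some $k$. By Lemma 3.3, $\mathcal F/I$ is not deep. ∎

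## 4. The stable primes of $\mathcal F$

**Theorem 4.1.** The stable primes of $\mathcal F$ that contain a maximal ideal of $Z$ are in bijection with the parameters $(s,J)$. Each such prime $I$ is the annihilator of a simple $U$-module. Moreover,
$$[\mathcal F/I:V_\mu]=\dim\operatorname{Hom}_H\big(V_\mu,\ \mathcal U(\mathfrak h)/J\big), \tag{4.1}$$
where $V_\mu$ on the right is the simple $G$-module.

Every $t\in T$ is uniquely of the form $sq^{2\lambda}$ with $s\in T_c$ and $\lambda\in P_{\mathbb R}$. Fix $s$ and a square root $s^{1/2}\in T_c$. By Steinberg's theorem, the stabilizer $W_s$ is the Weyl group of $H$. We work in two settings at once.

- **Quantum.** Here $\mathcal R=\mathcal F$, and $M(\lambda)$ is the Verma module of $U$ with highest weight $s^{1/2}q^{\lambda-\rho}$. The letter $V$ denotes a finite-dimensional $U$-module.
- **Classical.** Here $\mathcal R=\mathcal U(\mathfrak h)$, and $M(\lambda)$ is the Verma module of $\mathfrak h$ with highest weight $\lambda-\rho_H$. The letter $V$ denotes a finite-dimensional $G$-module. Every simple $H$-module is a summand of some $V$, and every ideal of $\mathcal R$ is stable.

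In both settings $\lambda\in P_{\mathbb R}$. Let $\mathscr O$ be the BGG category whose simple objects are the heads $L(\lambda)$ of the $M(\lambda)$. Its central characters correspond to $P_{\mathbb R}/W_s$. The module $V\otimes M(\lambda)$ has a Verma flag in which $M(\lambda+\nu)$ occurs $\dim V[\nu]$ times.

### 4.1. Comparing the categories

**Proposition 4.2.** The two categories $\mathscr O$ are equivalent, by an equivalence matching $M(\lambda)$ with $M(\lambda)$.

*Proof.* Fix an orbit $\Xi=W_s\lambda_0$. Let $\mathbb S$ be the completed local ring of $(\operatorname{Lie}T)^*$ at $0$. Deform all weights by adding the tautological $\mathbb S$-valued weight.

The usual construction of projectives by truncated induction (see [Fi]) uses only the triangular decomposition, so it applies in both settings. It identifies the $\Xi$-parts of the two deformed categories with modules over split quasi-hereditary $\mathbb S$-algebras $\mathsf E_1$ and $\mathsf E_2$, finite and free over $\mathbb S$. The standard and costandard objects $\Delta_\lambda,\nabla_\lambda$ ($\lambda\in\Xi$) are the deformed Verma and dual Verma modules. It suffices to find an $\mathbb S$-linear Morita equivalence matching the $\Delta_\lambda$, and then to specialize to the closed point.

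*Step 1: codimension one.* By (Q4), both algebras are split semisimple over $\operatorname{Frac}\mathbb S$. Recall that $|\alpha(s)|=1$ and that $\lambda$ is real. So in both settings, a factor of the Shapovalov determinant is a non-unit exactly when $\alpha$ is a root of $H$ and $m=\langle\lambda,\alpha^\vee\rangle$. It is then a unit times $\alpha^\vee\in\mathbb S$.

Let $\mathfrak p\subset\mathbb S$ be a prime of height one. Then $(\nabla_\lambda/\Delta_\lambda)_{\mathfrak p}=0$, unless $\mathfrak p=(\alpha^\vee)$ for a positive root $\alpha$ of $H$ with $\langle\lambda,\alpha^\vee\rangle\in\mathbb Z_{>0}$. In that case, its weight spaces have the same lengths as those of $\Delta_{s_\alpha\lambda}$ over the residue field of $\mathfrak p$. The latter module is simple, again by (Q4), so the two modules are isomorphic.

For $\mu\ne\lambda$ we have $\operatorname{Ext}^1(\Delta_\mu,\Delta_\lambda)=\operatorname{Hom}(\Delta_\mu,\nabla_\lambda/\Delta_\lambda)$. At $\mathfrak p$, this is therefore $\mathbb S_{\mathfrak p}/\mathfrak p$ for the pairs $\mu=s_\alpha\lambda$ just described, and zero otherwise.

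These pairs are disjoint. An unpaired standard object is projective at $\mathfrak p$. For a pair, the indecomposable projectives are $\Delta_\lambda$ and the nonsplit extension $D$ of $\Delta_{s_\alpha\lambda}$ by $\Delta_\lambda$. Their morphisms are generated by $i:\Delta_\lambda\to D$ and $r:D\to\Delta_\lambda$, with the single relation $ri=\alpha^\vee$. Hence the two categories are equivalent at $\mathfrak p$, compatibly with standard objects.

*Step 2: a common endomorphism ring.* The algebra generated by the negative root vectors is a noetherian domain. So a Verma module has a simple socle, this socle is a Verma module, and the quotient by it is torsion. In particular, exactly one composition factor is itself a Verma module.

Let $\mathsf P_j$ be the sum of the projective $\mathsf E_j$-covers of the simple Verma modules. Then $\operatorname{Hom}(\mathsf P_j,\nabla_\lambda)$ is free of rank one, and its generator is surjective by Nakayama's lemma. So each $\Delta_\lambda$ occurs once in $\mathsf P_j$. At $\mathfrak p$, this forces $\mathsf P_j$ to be the sum of the unpaired standard objects and the extensions $D$.

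The ring $\operatorname{End}\mathsf P_j\subset(\operatorname{Frac}\mathbb S)^\Xi$ is $\mathbb S$-free, so it is the intersection of its localizations at height one primes. By Step 1, it is the same ring $\mathcal Z$ for $j=1,2$.

*Step 3: gluing.* Put
$$\mathbb V_j=\operatorname{Hom}(\mathsf P_j,-),\qquad \mathbb W_j=(\mathsf P_j\otimes_{\mathcal Z}-)/(\mathbb S\text{-torsion}),\qquad\mathbb T=\mathbb W_2\mathbb V_1.$$
For $\nabla$-filtered $X$, the map $\mathbb W_j\mathbb V_jX\to X$ is onto and generically bijective, hence bijective. Since $\mathbb V_1\nabla_\lambda\cong\mathbb V_2\nabla_\lambda$, we get $\mathbb T\nabla_\lambda\cong\nabla_\lambda$. On $\nabla$-filtered modules, the localization of $\mathbb T$ at $\mathfrak p$ agrees with the equivalence of Step 1.

We show by induction on the length of a filtration that $\mathbb T$ is exact on $\nabla$-filtered modules and preserves them. Let $0\to X'\to X\to X''\to0$ be an exact sequence of such modules. Then
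$$0\to\mathbb TX'\to\mathbb TX\to\mathbb TX''\to0$$
is a complex of torsion-free modules. It is surjective on the right and exact at every $\mathfrak p$. By induction $\mathbb TX'$ is $\mathbb S$-free. So the kernel in the middle lies in $\bigcap_{\mathfrak p}(\mathbb TX')_{\mathfrak p}=\mathbb TX'$, and the complex is exact.

By the five lemma, the natural map $\mathbb V_1X\to\mathbb V_2\mathbb TX$ is bijective. By symmetry, $\mathbb W_1\mathbb V_2$ is an exact inverse of $\mathbb T$. Contravariant duality turns $\mathbb T$ into an exact equivalence of the $\Delta$-filtered categories. Their projective objects are the projective modules, so we obtain the required Morita equivalence. ∎

### 4.2. Comparing annihilators

Let $\lambda_0$ be dominant for $H$. Put $M=M(\lambda_0)$, let $\chi$ be its central character, and put $\mathcal R_\chi=\mathcal R/\mathcal R\ker\chi$. The module $M$ is projective in $\mathscr O$, and hence so is each $V\otimes M$. In this subsection, ideals are stable ideals of $\mathcal R_\chi$, and simple modules are the $L(w\lambda_0)$ with $w\in W_s$.

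Let $\mathcal H(V,V')$ be the space of equivariant maps $V\to V'\otimes\mathcal R_\chi$. We view its elements as matrices over $\mathcal R_\chi$ and compose them as such. The entries of $\phi\in\mathcal H(V,V')$ span a stable subspace. By (2.1), the right ideal they generate is two-sided.

For any module $X$ killed by $\ker\chi$, such a matrix induces a morphism $\phi_X:V\otimes X\to V'\otimes X$. This gives a bijection
$$\mathcal H(V,V')\ \cong\ \operatorname{Hom}(V\otimes M,V'\otimes M). \tag{4.2}$$
Indeed, the map is injective by (Q3). Both sides have dimension $\dim(V^*\otimes V')[0]$. For the left side this is (Q3). For the right side it holds because $M$ is the projective cover of $L(\lambda_0)$, which occurs in no other Verma module.

**Lemma 4.3.** For every ideal $I$ we have $I=\operatorname{Ann}(M/IM)$ and
$$\dim\operatorname{Hom}(V,\mathcal R_\chi/I)=\dim\operatorname{Hom}(V\otimes M,M/IM).$$
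The submodules $IM$ are exactly the images of morphisms $V\otimes M\to M$. The stable primes are exactly the annihilators of simple modules.

*Proof.* For $\phi\in\mathcal H(V,\mathbb C)$, the image of $\phi_M$ is $I_\phi M$, where $I_\phi$ is generated by the entries of $\phi$. Since $M$ is noetherian, every $IM$ is the image of some $\phi'_M$, where $\phi'\in\mathcal H(V',\mathbb C)$ has entries in $I$.

If $\phi_M$ has image in $IM$, it factors through $\phi'_M$ by projectivity. By (4.2), the entries of $\phi$ then lie in $I$. This proves the first three assertions.

Stable ideals carry submodules to submodules, so annihilators of simple modules are stable primes. Conversely, a stable prime $I=\operatorname{Ann}(M/IM)$ contains a product of the annihilators of the composition factors of $M/IM$. So it equals one of them. ∎

**Lemma 4.4.** Let $L,L'$ be simple. Then $\operatorname{Ann}L'\subset\operatorname{Ann}L$ if and only if $\epsilon_{L'}=0$ implies $\epsilon_L=0$, for all $V$ and all idempotents $\epsilon\in\mathcal H(V,V)$.

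*Proof.* The condition $\epsilon_L=0$ says that the entries of $\epsilon$ lie in $\operatorname{Ann}L$. This proves necessity.

Put $I=\operatorname{Ann}L$ and $I'=\operatorname{Ann}L'$, and suppose $I'\not\subset I$. By Lemma 4.3, ideals satisfy the descending chain condition. Choose an ideal $D$ minimal among those strictly containing $I$. Primeness gives $DI'+I=D$.

Choose $\phi\in\mathcal H(V,\mathbb C)$ with entries in $D$, not all in $I$. Replacing $\phi$ by $\phi\epsilon$, we may assume that $\phi=\phi\epsilon$ for a primitive idempotent $\epsilon$. Then $\epsilon_L\ne0$.

The entries of $\phi$ generate $D$ modulo $I$. Hence $\phi:V\otimes I'\to D/I$ is onto. By complete reducibility, there is $f\in\mathcal H(V,V)$ with entries in $I'$ such that $\phi f\equiv\phi \pmod I$.

Then $\phi(\epsilon f\epsilon)^n\equiv\phi$ for all $n$, so $\epsilon f\epsilon$ is not nilpotent. It is therefore invertible in the finite-dimensional local algebra $\epsilon\mathcal H(V,V)\epsilon$. Thus $\epsilon$ has entries in $I'$, and $\epsilon_{L'}=0$. ∎

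For an idempotent $\epsilon\in\mathcal H(V,V)$, put $\theta_\epsilon X=\epsilon_X(V\otimes X)$. This is an exact functor on modules killed by $\ker\chi$.

**Lemma 4.5.** If $[\theta_\epsilon M]=\sum_\nu n_\nu[M(\lambda_0+\nu)]$ in the Grothendieck group, then
$$[\theta_\epsilon M(w\lambda_0)]=\sum_\nu n_\nu[M(w\lambda_0+w\nu)]\qquad(w\in W_s).$$

*Proof.* We give the quantum proof. The classical one is the same, with $W_s$ in place of $W$.

Lift $\epsilon$ to an equivariant map $\tilde\epsilon:V\to V\otimes\mathcal F$. It acts on $V\otimes M_\Lambda$ for every $\Lambda\in T$, and it preserves the standard filtration with quotients $V[\nu]\otimes M_{\Lambda q^\nu}$.

Let $f_\nu$ be the trace of the induced endomorphism of $V[\nu]$. These traces are determined recursively by the traces of $\tilde\epsilon$ on weight spaces. Since $\mathcal F\subset U^{\rm ev}$, they are regular functions of $t=(\Lambda q^\rho)^2$.

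Take $\Lambda=q^{\lambda-\rho}$ with $\lambda\in P$ sufficiently dominant, and take $w\in W$. Then $M_{q^{w\lambda-\rho}}\subset M_{q^{\lambda-\rho}}$. Tensoring with $V$ and separating central characters gives inclusions
$$V[w\nu]\otimes M_{q^{w(\lambda+\nu)-\rho}}\subset V[\nu]\otimes M_{q^{\lambda+\nu-\rho}}$$
that commute with $\tilde\epsilon$. Hom spaces between Verma modules have dimension at most one. So these inclusions identify the two endomorphisms of the multiplicity spaces. By Zariski density,
$$f_{w\nu}(wt)=f_\nu(t)\qquad(t\in T,\ w\in W). \tag{4.3}$$
Now take $t=sq^{2\lambda_0}$. At $t$ and its $W_s$-translates, $\tilde\epsilon$ acts as an idempotent, so the traces are the required multiplicities. ∎

*Proof of Theorem 4.1.* Projectives are determined by their Verma multiplicities. So the equivalence of Proposition 4.2 matches the modules $V_\mu\otimes M$ in the two settings. By (4.2), it also matches their summands $\theta_\epsilon M$.

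By Lemma 4.5 and the equality of decomposition numbers, the classes $[\theta_\epsilon L]$ agree in the two settings. By Lemma 4.4, the inclusions among the ideals $\operatorname{Ann}L(w\lambda_0)$ are then the same in both. Lemma 4.3 now gives a bijection
$$I=\operatorname{Ann}_{\mathcal F}L(\lambda)\ \longleftrightarrow\ J=\operatorname{Ann}_{\mathcal U(\mathfrak h)}L(\lambda),\qquad\lambda\in W_s\lambda_0.$$
By (Q3), letting $s$ and $\lambda_0$ vary gives the bijection of the theorem.

By Lemma 4.4, $J$ is determined by the lists $(n_\nu)$ of those idempotents whose entries lie in $I$. So (4.3) shows that the bijection does not depend on the choice of $s$ in its $W$-orbit.

It remains to prove (4.1). Consider the images $M'$ of morphisms $V\otimes M\to M$ such that $M/M'$ has a composition factor with annihilator contained in $I$. By Lemma 4.3, $IM$ is one of them. If $I'M$ is another, then $I'\subset I$. So $IM$ is the largest.

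This description is preserved by the equivalence, which therefore matches $M/IM$ with $M/JM$. The dimension formula in Lemma 4.3 gives (4.1). ∎

## 5. Proofs of the main results

### 5.1. Multiplicities and conjugacy classes

Let $I$ correspond to $(s,J)$, and put $C=C(s,J)$. By (4.1) and Frobenius reciprocity, $\mathcal F/I$ has the same multiplicities as the finitely generated commutative $G$-algebra
$$\mathcal S=\big(\mathbb C[G]\otimes\operatorname{gr}(\mathcal U(\mathfrak h)/J)\big)^H.$$
Its reduced spectrum is the irreducible affine variety $Y=G\times^H\overline{He}$. The map $Y\to G$, $[g,x]\mapsto gs\exp(x)g^{-1}$, identifies the dense orbit of $Y$ with $C$.

The powers of the nilradical filter $\mathcal S$ by finitely many finitely generated equivariant $\mathbb C[Y]$-modules $\mathcal M_j$, with $\mathcal M_0=\mathbb C[Y]$. Their generic ranks add up to $m(J)$.

By the Hadžiev–Grosshans theorem [Gr], $\mathbb C[Y]^N$ is finitely generated, and each $\mathcal M_j^N$ is a finitely generated module over it. Hence $\mathcal F/I$ is deep, respectively bounded, if and only if $\mathbb C[Y]$ is.

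**Lemma 5.1.** The module $\mathcal F/I$ is deep if and only if $C$ meets $Bw_0B$. It is bounded if and only if $C$ is spherical.

*Proof.* Let $\delta_\lambda(g)$ be the coefficient of the lowest weight vector in $gv_\lambda$. Under conjugation, $\delta_\lambda$ is a highest weight vector of weight $\lambda+\tau\lambda$. It vanishes nowhere on $Bw_0B$. So if $C$ meets $Bw_0B$, then $\mathbb C[Y]$ contains every $V_{\lambda+\tau\lambda}$ and is deep.

Conversely, suppose $\mathbb C[Y]$ has a highest weight vector $f$ of regular weight $\mu$. Let $BwB$ be the cell that meets $C$ in a dense open set. Choose $x$ in this set with $f(x)\ne0$. Comparing tangent spaces gives
$$(1-\operatorname{Ad}x)\mathfrak g\subset\mathfrak b+(\operatorname{Ad}x)\mathfrak b.$$
Taking orthogonal complements gives $\mathfrak n\cap(\operatorname{Ad}x)\mathfrak n\subset\mathfrak g^x$.

Evaluation at $x$ is a $\mathfrak g^x$-fixed vector of $V_\mu^*$ with nonzero lowest weight component. Since $\mu$ is regular, no nonzero element of $\mathfrak n$ kills such a vector, as one sees from the terms of least height. So $\mathfrak n\cap(\operatorname{Ad}x)\mathfrak n=0$, which means $w=w_0$.

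By the Vinberg–Kimelfeld criterion [Gr], $Y$ has a dense $B$-orbit if and only if $\mathbb C[Y]$ is multiplicity free. If it is not, take linearly independent highest weight vectors $f,g$ of the same weight. The products $f^ig^{n-i}$ are linearly independent, so the multiplicities are unbounded. ∎

### 5.2. Proof of Theorem 1(a)

The algebra $A$ is a quotient of $\mathcal F$, so it is noetherian of countable dimension over $\mathbb C$. Hence its semiprime ideals are intersections of primitive ideals, and its simple modules have only scalar endomorphisms.

The *core* of an ideal is the intersection of its $T$-translates, that is, its largest graded subideal. We use the theorem of Moeglin–Rentschler, Vonessen and Lorenz [Lo]: for a rational action of an affine algebraic group on an algebra, two rational ideals with the same core are conjugate. Primitive ideals of $A$ are rational, because the endomorphisms of simple modules are scalars.

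The core of a primitive ideal is a graded prime containing a maximal ideal of $Z$. Conversely, let $\mathfrak a$ be such a graded prime. It is semiprime, since its radical is $T$-stable. So it is the intersection of the cores of the primitive ideals containing it. By Proposition 3.2 and Theorem 4.1, there are only finitely many such cores. Hence $\mathfrak a$ is one of them.

Thus the $T$-orbits of primitive ideals correspond to the graded primes containing a maximal ideal of $Z$. By Propositions 3.2 and 3.4 and Theorem 4.1, these correspond to the parameters for which $\mathcal F/I$ is deep. Lemma 5.1 finishes the proof. ∎

### 5.3. Proof of Theorem 1(b)

Let $\mathfrak q$ be a primitive ideal with core $\mathfrak a=\pi(I)$, and put $\bar A=A/\mathfrak a$.

Suppose $\mathfrak q$ has finite codimension. Every graded piece of $\bar A$ embeds in $A/\mathfrak q$, and $\mathcal F^+/I^+$ embeds in $\bar A$. So $\mathcal F/I$ is bounded, and $C$ is spherical by Lemma 5.1.

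Suppose $C$ is spherical. By Lemma 5.1 and Proposition 3.2, the graded pieces of $\bar A$ are finite-dimensional.

Let $\mu\in P$ satisfy $\tau\mu=-\mu$. Then $h_\mu$ has degree $0$, so it is algebraic in $\bar A$. Hence conjugation by $h_\mu$ has finitely many eigenvalues. By (1.1), it acts on $\bar A_\gamma$ by $q^{2(\mu,\gamma)}$. So the degrees occurring in $\bar A$ lie in finitely many cosets of $P^\tau$, and therefore in finitely many cosets of $2P^\tau$.

For $\mu\in P^\tau$, the element $h_\mu$ is a central unit of degree $-2\mu$. Thus $\bar A$ is a finite module over the central Laurent polynomial ring $Z_0=\sum_{\mu\in P^\tau}\mathbb Ch_\mu$. All its simple modules are therefore finite-dimensional. ∎

### 5.4. Proof of Theorem 1(c)

The elements $k_\mu=q^{(\mu,\tau\mu)/2}h_\mu$ satisfy $k_\mu*k_\nu=k_{\mu+\nu}$. By (1.1) and simplicity, $\Sigma$ is the sum of their joint eigenspaces. The eigenvalues have the form
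$$\mu\mapsto c(\mu)\,q^{(\mu,\beta-\tau\beta)},\qquad\beta\in Q/Q^\tau, \tag{5.1}$$
for one character $c$ of $P$.

So $\Sigma$ is a $Q/Q^\tau$-graded module. Elements of $T$ that are trivial on $Q^\tau$ therefore fix its isomorphism class. Hence $n(\Sigma)$ is the size of an orbit of the $2$-group $\operatorname{Hom}(Q^\tau/2P^\tau,\pm1)$.

The algebra $\bar A$ is graded prime and finite over the graded field $Z_0$, so it is graded simple. By §5.2, all its simple modules lie in one $T$-orbit. It is free over $Z_0$ and semiprime, so its general fibre is semisimple. Since $T$ is transitive on the characters of $Z_0$, every fibre is semisimple. Therefore
$$n(\Sigma)(\dim\Sigma)^2=\sum_{\gamma\in P/2P^\tau}\dim\bar A_\gamma=\sum_j\ \sum_{\gamma\in P/2P^\tau}\ \lim_{k\to\infty}\dim(\mathcal M_j^N)_{\gamma+2k\rho}. \tag{5.2}$$

Put $\delta=\delta_\rho$. By multiplicity freeness, the invariants of the diagonalizable group $\ker(2\rho)$ in $\mathbb C[Y]^N$ form the ring $\mathbb C[\delta]$. So $\bigoplus_k(\mathcal M_j^N)_{\gamma+2k\rho}$ is a finitely generated $\mathbb C[\delta]$-module. The limit in (5.2) is therefore $\dim\mathcal M_j^N[\delta^{-1}]_\gamma$.

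By §5.3, the weight monoid of $\mathbb C[Y]^N$ meets only finitely many cosets of $P^\tau$. Since $P/P^\tau$ is torsion-free, it lies in $P^\tau$. It contains $2\lambda$ for every dominant $\lambda\in P^\tau$. Hence every highest weight vector divides a power of $\delta$, and $\mathbb C[Y]^N[\delta^{-1}]$ is the group algebra of $\mathfrak X(C)$.

The inner sum in (5.2) is thus $[\mathfrak X(C):2P^\tau]$ times the rank of $\mathcal M_j^N$ over $\mathbb C[Y]^N$.

The open set $\{\delta\ne0\}\subset Y$ is the preimage of $Bw_0B=Nw_0B$. It maps $N$-equivariantly to $N$, so it is a trivial principal $N$-bundle. Hence the rank of $\mathcal M_j^N$ equals the generic rank of $\mathcal M_j$. Summing over $j$ proves (c). ∎

### 5.5. The corollaries

*Proof of Corollary 2.* The decomposition (5.1) also holds for a finite-dimensional simple $\widetilde{\mathbf U}^\imath$-module, with $c$ a character of $Q$. Extending $c$ to $P$ extends the action to $A$.

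Conversely, the eigenspaces (5.1) of a finite-dimensional simple $A$-module are already separated by the $k_\mu$ with $\mu\in Q$. So its restriction to $\widetilde{\mathbf U}^\imath$ is simple. By Schur's lemma, two extensions differ by a twist $h_\mu\mapsto\mu(z)h_\mu$ with $z\in\operatorname{Hom}(P/Q,\mathbb C^\times)=Z(G)$.

By (2.2), this twist lifts to the automorphism of $\mathcal F$ that acts on $\operatorname{ad}(U)K_{2\lambda}$ by $\lambda(z)$. That is the restriction of the automorphism of $U^{\rm ev}$ which sends $K_{2\mu}$ to $\mu(z)K_{2\mu}$ and fixes $E_iK_i^{-1}$ and $F_i$. It multiplies $t$ by a central element. So the twists act on parameters by $(s,J)\mapsto(zs,J)$.

By [LW, Proposition 6.2], $\mathbf U^\imath_\varsigma$ is the quotient of $\widetilde{\mathbf U}^\imath$ obtained by prescribing a character on the central elements $k_\mu$, $\mu\in Q^\tau$. The torus $T$ is transitive on such characters. By §5.4, the stabilizer of one of them acts on isomorphism classes through $\operatorname{Hom}(Q^\tau,\pm1)$. The corollary now follows from Theorem 1(b). ∎

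*Proof of Corollary 3.* By Joseph's classification in type $A$ (see [Ja]), a primitive ideal of $\mathcal U(\mathfrak{gl}_k)$ is given by one semistandard tableau for each coset of $\mathbb Z$. The entries are the coordinates of the infinitesimal character. The columns of the Jordan diagram of $e$ are the columns of these tableaux, taken together.

Apply this to each block of $\mathfrak h$, and replace the entries by the corresponding eigenvalues of $sq^{2\lambda}\in SL_n$. The first row of the table becomes the stated condition on the columns.

In type $A$ one has $(1+\tau)P=Q^\tau$. The functions $\delta_\lambda$ give $(1+\tau)P\subset\mathfrak X(C)$. Also $\mathfrak X(C)\subset P^\tau$ by §5.4, and $\mathfrak X(C)\subset Q$ because $Z(G)$ acts trivially on $C$. Hence $\mathfrak X(C)=Q^\tau$.

A nontrivial element of $\operatorname{Hom}(Q^\tau/2P^\tau,\pm1)$ changes the sign of some $h_\mu$. By (5.1), the eigenvalues of $h_\mu$ on $\Sigma$ have positive ratios, so this twist changes the isomorphism class of $\Sigma$. Therefore $n(\Sigma)=[Q^\tau:2P^\tau]$, and Theorem 1(c) gives $(\dim\Sigma)^2=m(J)$. ∎
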